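\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\dd}{\mathrm d}
\newcommand{\prop}{\operatorname{prop}}

\title{The $L^1$ Coarse Baum-Connes Conjecture for Spaces with Bounded Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

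\begin{document}
\begin{abstract}
We prove that the $L^1$ coarse Baum-Connes conjecture holds for every metric space with bounded geometry. For these spaces and every $p\in[1,\infty)$, we also show that the $L^p$ coarse assembly map becomes an isomorphism once the operator norm is replaced by an unconditional norm. We give an application to positive scalar curvature.
\end{abstract}
\maketitle

\section{Introduction}

The index of an elliptic operator on an open manifold lies in the $K$-theory of the Roe algebra. The coarse Baum-Connes conjecture \cite{HR} predicts that this $K$-theory is coarse $K$-homology, which can be computed by cutting and pasting. Zhang and Zhou \cite{ZZ} studied the analogous conjecture for the $L^p$ Roe algebra $B^p(X)$, $1\le p<\infty$. Their motivation, which goes back to Lafforgue \cite{Laf}, is the hope that Banach algebras can avoid the obstructions that property (T) creates for $C^*$-algebras.

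So far the positive results have required geometric hypotheses of the same kind as for $p=2$. Zhang and Zhou proved the conjecture under finite asymptotic dimension. Shan and Wang \cite{SW} proved injectivity for spaces that coarsely embed into Hadamard manifolds. Wang, Xie, Yu and Zhu \cite{WXYZ} proved a variant of the conjecture for bounded geometry spaces that coarsely embed into some $\ell^q$, $q<\infty$, and Guo, Luo and Wang \cite{GLW} showed that the variant is equivalent to the original for $1<p<\infty$. In the other direction, surjectivity fails for certain expanders for every $p\in(1,\infty)$ \cite{HLS,CN}. Recent preprints show that for $p=2$ injectivity also fails under bounded geometry, for both the reduced and the maximal Roe algebra \cite{ONov,OMax}.

The main theorem of this paper says that for $p=1$ no further hypothesis is needed.

\begin{theorem}[see Theorem \ref{Thm:Main}]\label{Intro:A}
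The $L^1$ coarse Baum-Connes conjecture holds for every proper metric space with bounded geometry.
\end{theorem}

This covers all finitely generated groups, all expanders, and the spaces of \cite{ONov,OMax}. For $p=1$ and bounded geometry, it answers the questions on coarsely embeddable spaces and on injectivity in \cite[Section 6]{ZZ}.

The feature of $p=1$ that we use is that the norm of a matrix on $\ell^1$ depends only on the absolute values of its entries. This feature can be imposed for any $p$. Let $A^{p,q}(X)$ be the completion of the algebraic $L^p$ Roe algebra in which the norm of $T=(T_{xy})$ is the norm of the scalar matrix $(\|T_{xy}\|)$ on $\ell^q(X)$.

\begin{theorem}[see Theorem \ref{Thm:Main} and Corollary \ref{Cor:Compare}]\label{Intro:B}
Let $X$ have bounded geometry and let $p,q\in[1,\infty)$. The assembly map from the $L^p$ coarse $K$-homology of $X$ to $K_*(A^{p,q}(X))$ is an isomorphism. It identifies the $L^p$ coarse assembly map with the map on $K$-theory induced by the inclusion $A^{p,p}(X)\to B^p(X)$.
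\end{theorem}

Thus every failure of the $L^p$ conjecture under bounded geometry, including the classical case $p=2$, is due to the choice of completion. Some vanishing theorems can be proved directly in the unconditional norm, and then Theorem \ref{Intro:B} replaces the coarse Novikov conjecture. This gives a geometric application of the kind asked for in \cite[Section 6]{ZZ}.

\begin{theorem}[see Theorem \ref{Thm:PSC}]\label{Intro:C}
Let $M$ be a complete connected spin manifold with Ricci curvature bounded below and uniformly positive scalar curvature. Then the class of the Dirac operator vanishes in the coarse $K$-homology of $M$.
\end{theorem}

In particular $M$ is not uniformly contractible, as conjectured by Gromov. We claim no priority for this consequence: a width estimate that implies it appears in \cite{OWidth}, and closed aspherical manifolds are also treated in \cite{OIness,Ahat}. Theorem \ref{Intro:C} concerns the whole integral $K$-homology class, and it involves no group action.

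We now describe the proof. Suppose that $X$ has a slowly varying map to the unit sphere of $\ell^2(X)$ which sends each $x$ to a vector supported near $x$. Twisting by a Bott element then cuts any $K$-theory class into uniformly bounded pieces. Expanders have no such map. We therefore replace each point $x$ by a contractible space $U_x$ which records a path of length about $b$ arriving at $x$. On these spaces a slowly varying map always exists. We transfer a $K$-theory class to the de Rham complexes of the $U_x$ and twist there. The difficulty is that the chain homotopies in the transfer have size $b^{1/2}$, while the derivative of the Bott element has size $b^{-1/2}$, and their product must be small. By bounded geometry there are only $e^{O(b)}$ paths, and an entropy argument turns this into an extra factor $(\log b)^{-1/2}$.

Several ideas are borrowed. Unconditional completions, and the use of complexes of Banach spaces to compute their $K$-theory, are due to Lafforgue \cite{Laf}. Theorem \ref{Intro:B} is a coarse analogue of the Bost conjecture studied there. The closest statement without geometric hypotheses that we know in the literature is the $\ell^1$ Bass conjecture \cite{OBass}, which concerns traces. Transfers with contractible fibres and homotopy actions come from \cite{FJ,BL}, and twisting by a Bott element from \cite{Yu00}. Our first map to the sphere is modelled on that of Besson, Courtois and Gallot \cite{BCG}. The entropy argument is a pointwise form of the identity of Guo, Shamai and Verd\'u \cite{GSV}.

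Section 2 defines the algebras and the obstruction group. Section 3 constructs the complexes and proves the estimates. Section 4 proves Theorems \ref{Intro:A} and \ref{Intro:B}. Section 5 contains the applications, and Section 6 lists two open problems.

\section{$L^p$ coarse assembly maps}

A proper metric space has \emph{bounded geometry} if it has a coarsely dense subset $X$ in which, for each $r$, the balls of radius $r$ have at most $N_r<\infty$ points. Both sides of the assembly map are coarse invariants, so we work with such a discrete space $X$. We fix a total order on $X$.

\subsection{Roe algebras}

\begin{definition}
Let $p,q\in[1,\infty)$. Let $\C^p[X]$ be the algebra of matrices $T=(T_{xy})_{x,y\in X}$ of uniformly bounded compact operators on $\ell^p$ for which $\prop(T)=\sup\{d(x,y):T_{xy}\ne0\}$ is finite. The \emph{$L^p$ Roe algebra} $B^p(X)$ is its completion in the operator norm on $\ell^p(X,\ell^p)$. The \emph{unconditional Roe algebra} $A^{p,q}(X)$ is its completion in the norm
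$$T\longmapsto\big\|(\|T_{xy}\|)_{x,y}\big\|_{\cL(\ell^q(X))}.$$
\end{definition}

Here $\cL$ denotes bounded operators. The inclusion $A^{p,p}(X)\to B^p(X)$ is contractive. Each of these norms satisfies
\begin{equation}\label{eq:equiv}
\sup_{x,y}\|T_{xy}\|\le\|T\|\le N_r\sup_{x,y}\|T_{xy}\|\qquad\text{if }\prop(T)\le r.
\end{equation}
In the rest of this section $B$ stands for either $B^p$ or $A^{p,q}$.

\subsection{Localization algebras}

Let $P_d$ be the Rips complex of $X$, whose simplices are the subsets of diameter at most $d$. We give it the $\ell^1$ path metric. Let $Z_d$ be its set of rational points, and let $\pi:Z_d\to X$ send a point to the first vertex of its support. Let $\C^p[P_d]$ be the algebra of locally compact operators of finite propagation on the $P_d$-module $\ell^p(Z_d\times\N)$. The fibres of $\pi$ cut such an operator into blocks $T_{xy}$, so the norms above define completions $B(P_d)$.

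\begin{definition}
The \emph{localization algebra} $B_L(P_d)$ is the completion, in the supremum norm, of the bounded uniformly continuous functions $f:[0,\infty)\to\C^p[P_d]$ for which $\prop f(t)$ is bounded and tends to $0$. The \emph{obstruction algebra} $B_{L,0}(P_d)$ is the kernel of evaluation at $0$.
\end{definition}

These algebras increase with $d$. Bijections $\pi^{-1}(x)\times\N\cong\N$ identify the $B(P_d)$ with increasing subalgebras of $B(X)$ with dense union, compatibly up to conjugation by isometries of propagation zero. So evaluation at $0$ defines the \emph{assembly map}
$$\mu:\lim_{d\to\infty}K_*(B_L(P_d))\longrightarrow\lim_{d\to\infty}K_*(B(P_d))=K_*(B(X)).$$
The \emph{$L^p$ coarse Baum-Connes conjecture} states that $\mu$ is an isomorphism for $B=B^p$. It is formulated in \cite{ZZ} with nerves of covers. This is equivalent, since the nerve of the cover by $d$-balls lies between $P_d$ and $P_{2d}$. We write $KX^p_*(X)$ for the domain of $\mu$ when $B=B^p$. For $p=2$ it is the usual coarse $K$-homology \cite{Yu97}.

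\begin{lemma}\label{Lemma:Domain}
For $B=A^{p,q}$ the domain of $\mu$ is canonically isomorphic to $KX^p_*(X)$. For $q=p$ the isomorphism is induced by inclusion.
\end{lemma}
\begin{proof}
The ideal $C_0([0,\infty),B(P_d))$ of $B_L(P_d)$ is contractible. The quotient is the completion in the seminorm $\limsup_t\|f(t)\|$. By \eqref{eq:equiv} these seminorms for $A^{p,q}$ and $B^p$ are equivalent.
\end{proof}

\subsection{Obstruction group}

Evaluation at $0$ is surjective, so $\mu$ is an isomorphism if and only if
\begin{equation}\label{eq:obstruction}
\lim_{d\to\infty}K_*(B_{L,0}(P_d))=0.
\end{equation}
Let $\mathcal C$ be a family of pairwise disjoint closed simplices of $P_d$. Let $B_{L,0}(\mathcal C)\subseteq B_{L,0}(P_d)$ be the closure of the functions $f$ as above with $f(0)=0$ whose values are supported in $\bigcup_{\Delta\in\mathcal C}\Delta\times\Delta$. We need the following form of the Eilenberg swindle of \cite{Yu97}.

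\begin{lemma}\label{Lemma:Swindle}
$K_*(B_{L,0}(\mathcal C))=0$.
\end{lemma}
\begin{proof}
By \eqref{eq:equiv} we may use the operator norm. Choose a vertex in each simplex. For $k\ge0$ and $m\ge1$, shrink each simplex towards that vertex by the ratio $(1-k/m)_+$. Lift these maps to injections of $(Z_d\cap\bigcup\mathcal C)\times\N$ into itself with pairwise disjoint images, and let $V_{k,m}$ be the resulting isometries. For $s\in[0,1]$ put
$$V_k(m-1+s)=\cos(\pi s/2)V_{k,m}+\sin(\pi s/2)V_{k,m+1}.$$
Writing $^+$ for the transpose, we have $V_k^+V_l=\delta_{kl}$. Extend $f$ by zero to $t<0$ and define
$$\alpha_r(f)(t)=\sum_{k\ge1}V_k(t)f(t-k+r)V_k^+(t),\qquad r\in[0,1].$$
For each $t$ the sum is finite and has norm at most $2\|f\|$. For $t\in[m-1,m]$ the $k$-th term has propagation at most $(1-k/m)_+\prop f(t-k+r)+4/m$, which tends to $0$ uniformly in $k$. So $\alpha_r$ is a homotopy of endomorphisms of $B_{L,0}(\mathcal C)$.

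The functions $V_0$, $V=\sum_{k\ge0}V_{k+1}V_k^+$ and their transposes are bounded, Lipschitz and of propagation $O(1/t)$, so they are multipliers. We have $\alpha_1(f)=V(V_0fV_0^++\alpha_0(f))V^+$. The two summands are orthogonal, and $V^+V$ acts on them as the identity. Hence $\alpha_{0*}=\alpha_{1*}=\mathrm{id}+\alpha_{0*}$.
\end{proof}

\section{Controlled complexes over a graph}

In this section $X$ is the vertex set of a graph of degree at most $D$, with path metric $\rho$ and closed balls $B(x,r)$. We write $x\sim y$ if $\rho(x,y)\le1$. The integer $b$ is large in terms of $D$. The letter $C$ denotes absolute constants, and $C_D$ denotes constants that depend only on $D$.

\subsection{Spaces of histories}

For a finitely supported real measure $m$ of total mass zero on a component of $X$, let $\|m\|_{KR}$ be the supremum of $|\sum_y m(y)f(y)|$ over real $1$-Lipschitz functions $f$. For a tuple $\xi=(\xi_1,\dots,\xi_b)$ of such measures define the norm
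$$\|\xi\|=\sup_a\Big\|\sum_ta_t\xi_t\Big\|_{KR}.$$
Here $a=(a_t)_{t\ge1}$ runs over the real sequences with $a_t=0$ for $t>b$ and $|\Delta^2a_t|\le b^{-2}e^{-t/b}$ for all $t$, where $\Delta a_t=a_{t+1}-a_t$. Such sequences satisfy $|a_t|\le1$. Let $S\xi=(0,\xi_1,\dots,\xi_{b-1})$. Since $\sum a_t(S\xi)_t=\sum a_{t+1}\xi_t$, we have
\begin{equation}\label{eq:shift}
\|S\xi\|\le e^{-1/b}\|\xi\|,\qquad \sum_ta_t((S-1)\xi)_t=\sum_t\Delta a_t\,\xi_t.
\end{equation}

\begin{construction}
Let $A_x$ be the finite dimensional affine space of tuples $\nu=(\nu_1,\dots,\nu_b)$, where $\nu_t$ is a real measure of total mass one on $B(x,t+1)$. Let $T_x$ be its space of translations, with the norm above, and put $\bar x=(\delta_x,\dots,\delta_x)$. For a path $\gamma=(x=x_0\sim x_1\sim\dots\sim x_{b+1})$ let
$$K_\gamma=\{\nu:\text{each }\nu_t\text{ is a probability measure on }\{x_0,\dots,x_{t+1}\}\}.$$
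Let $U_\gamma$ be the open $1$-neighbourhood of $K_\gamma$ in $A_x$, and let $U_x=\bigcup_\gamma U_\gamma$. Each $U_\gamma$ is convex and contains $\bar x$, so $U_x$ is star-shaped about $\bar x$. Define
$$\sigma_x(\nu)=(\delta_x,\nu_1,\dots,\nu_{b-1}),\qquad V_x(\nu)=\sigma_x(\nu)-\nu=(S-1)(\nu-\bar x).$$
The map $\sigma_x$ sends $A_x$ to $A_y$ whenever $x\sim y$, and its linear part is $S$. Finally put $G_x=\{g\in T_x:\|g\|\le1/(4b)\}$.
\end{construction}

On $K_\gamma$ we have $\|\nu_t-\delta_x\|_{KR}\le b+1$. So \eqref{eq:shift} gives $\|(S-1)V_x\|\le b\cdot b^{-2}(b+1)\le2$ there, and hence
\begin{equation}\label{eq:second}
\|(S-1)V_x\|\le6\quad\text{on }U_x.
\end{equation}

\begin{definition}
An affine map $\psi:U_x\to U_y$ with linear part $L$ has \emph{order} $\tau\in(0,1]$ if $\|L\|\le e^{-\tau/(2b)}$ and $\|LV_x-V_y\circ\psi\|\le4\tau$ on $U_x$.
\end{definition}

\begin{lemma}\label{Lemma:Maps}
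Let $x\sim y\sim w\sim x$, and let $g\in G_x$, $g'\in G_y$, $g''\in G_w$ and $s\in(0,1]$.
\begin{enumerate}
\item The map $\sigma_x+g'$ sends $U_x$ to $U_y$ and has order $1$.
\item The map $\psi_s=(1-s)\mathrm{id}+s(\sigma_x+g)$ sends $U_x$ to $U_x$, has order $s$, and satisfies $\|\partial_s\psi_s-V_x\circ\psi_s\|\le8$.
\item The map $\psi_s=(1-s)\,\sigma_x\circ(\sigma_x+g)+s\,\sigma_y\circ(\sigma_x+g')+g''$ sends $U_x$ to $U_w$, has order $1$, and satisfies $\|\partial_s\psi_s\|\le2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use $\|S\|\le e^{-1/b}\le1-1/(2b)$.

(1) We have $\sigma_xK_\gamma\subseteq K_{\gamma'}$ for $\gamma'=(y,x_0,\dots,x_b)$, so $U_\gamma$ is sent into $U_{\gamma'}$. Moreover
$$V_y(\sigma_x\nu+g')-SV_x(\nu)=(\delta_y-\delta_x,0,\dots,0)+(S-1)g',$$
which has norm at most $2$.

(2) We also have $\sigma_xK_\gamma\subseteq K_\gamma$, so $\psi_s$ preserves the convex set $U_\gamma$. Its linear part $L$ has norm at most $1-s/(2b)$, and $V_x\circ\psi_s-LV_x=s(S-1)g$. Finally $\partial_s\psi_s-V_x\circ\psi_s=g-s(S-1)(V_x+g)$, and we apply \eqref{eq:second}.

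(3) Explicitly,
$$\psi_s(\nu)=((1-s)\delta_x+s\delta_y,\delta_x,\nu_1,\dots,\nu_{b-2})+(1-s)Sg+sSg'+g''.$$
This bounds $\partial_s\psi_s$, and shows that $U_\gamma$ is sent into $U_{\gamma'}$ for $\gamma'=(w,y,x_0,\dots,x_{b-1})$. The linear part is $S^2$. The vector $S^2V_x-V_w\circ\psi_s$ is affine in $s$, and has norm at most $2+2$ at $s=0,1$ by the proof of (1).
\end{proof}

\subsection{Maps to Hilbert space}

We write $|\cdot|$ for the norm of a real Hilbert space.

\begin{construction}
Fix once and for all a smooth function $\varphi\ge0$ supported in $(0,1)$ with $\int\varphi^2=1$. Put
$$\alpha_t=\frac{\varphi(t/b)}{\sum_k\varphi(k/b)},\qquad\vartheta(s)=b^{-1/4}\varphi(s/\sqrt b),\qquad\lambda=1+\log(D+1).$$
For $\nu\in A_x$, $0\le s\le\sqrt b$ and $o\in B(x,b^2)$ define
$$m_s=\sum_t(\alpha_t+s\Delta\alpha_t)\nu_t,\qquad f_s(o)=\sum_ym_s(y)\rho(o,y).$$
Since $b$ is large, $\sum_t\Delta\alpha_t=-\alpha_1=0$, so $m_s$ has total mass one. Let $P_s$ be the probability measure on $B(x,b^2)$ proportional to $e^{-\lambda f_s}$, and put
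$$\Psi_x(\nu)(o)=\Big(\int\vartheta(s)^2P_s(o)\,ds\Big)^{1/2}.$$
This is a smooth map from $A_x$ to the unit sphere of $\ell^2(B(x,b^2))\subseteq\ell^2(X)$.
\end{construction}

\begin{lemma}\label{Lemma:Psi}
\begin{enumerate}
\item On $A_x$ we have $|\dd\Psi_x(\xi)(o)|\le C_Db^{-1}\|\xi\|\,\Psi_x(o)$ for every $o$.
\item On $U_x$ we have $|\dd\Psi_x(V_x)|\le C_Db^{-1/2}$.
\item If $\nu\in U_x$, $x\sim y$ and $g\in G_y$, then $|\Psi_y(\sigma_x\nu+g)-\Psi_x(\nu)|\le C_Db^{-1/2}$.
\item There is a set $Y_x$ of at most $e^{C_Db}$ unit vectors in $\ell^2(B(x,b^2))$ such that every point of $\Psi_x(U_x)$ is within $C_Db^{-1/2}$ of $Y_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $|\Delta^k\alpha_t|\le Cb^{-1-k}$ for $k\le3$, so $|\Delta^2(\alpha+s\Delta\alpha)|\le Cb^{-3}$. By the definition of the norm, $\|\dd m_s(\xi)\|_{KR}\le C\|\xi\|/b$. The same bound holds for $\dd f_s(\xi)(o)$. Hence $|\dd\log P_s(o)(\xi)|\le C_D\|\xi\|/b$, which gives (1).

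(2) By \eqref{eq:shift},
$$\dd m_s(V_x)=\partial_sm_s+s\sum_t\alpha_t((S-1)V_x)_t.$$
By \eqref{eq:second} the last term has norm at most $Cb^{-1/2}$. Thus $|\dd P_s(V_x)-\partial_sP_s|\le C_Db^{-1/2}P_s$ pointwise. Integration by parts in $s$ and the Cauchy--Schwarz inequality give
$$|\dd\Psi_x(V_x)(o)|\le\Big(\int\vartheta'(s)^2P_s(o)\,ds\Big)^{1/2}+C_Db^{-1/2}\Psi_x(o).$$
Now take the $\ell^2$ norm and use $\int\vartheta'^2=C/b$.

(3) Integrate (1) and (2) along the segment of Lemma \ref{Lemma:Maps}(2) from $\nu$ to $\sigma_x\nu$. This gives $|\Psi_x(\sigma_x\nu)-\Psi_x(\nu)|\le C_Db^{-1/2}$. At the point $\sigma_x\nu$ we have $|f_s(o)-\rho(o,x)|\le Cb$. So the measures $P_s$ which define $\Psi_x$ and $\Psi_y$ there give mass at most $e^{C\lambda b}\sum_{k\ge b^2}e^{-k}\le1/b$ to the complement of $B(x,b^2-1)$. On that ball they are proportional. Hence
$$|\Psi_x(\sigma_x\nu)-\Psi_y(\sigma_x\nu)|^2\le\|\Psi_x(\sigma_x\nu)^2-\Psi_y(\sigma_x\nu)^2\|_{\ell^1}\le C/b.$$
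The translation by $g$ is controlled by (1).

(4) By (1) it suffices to treat $\nu\in K_\gamma$. We can write $m_s=m^0+s\theta(m^+-m^-)$, where $\theta=\sum_t(\Delta\alpha_t)_+\le C/b$ and $m^0,m^+,m^-$ are probability measures on $\gamma$. Each of the three has the form
$$\delta_{x_0}+\sum_{k=1}^{b+1}c_k(\delta_{x_k}-\delta_{x_{k-1}}),\qquad1\ge c_1\ge\dots\ge c_{b+1}\ge0.$$
Round each $c_k$ up or down to a multiple of $1/b$, independently at random and preserving its mean. The formulas above, applied to the rounded measures, define $\hat f_s$, $\hat P_s$ and a unit vector $\hat\Psi$.

Let $Y_x$ be the set of all possible outcomes $\hat\Psi$, for all $\gamma$ and $\nu$. There are at most $(D+1)^{b+1}$ paths. For each of the three measures there are at most $4^{b+1}$ monotone sequences $\lfloor bc_k\rfloor$, and $2^{b+1}$ ways to round. So $|Y_x|\le(8^3(D+1))^{b+1}$.

The difference $\hat f_s(o)-f_s(o)$ is a sum of $3(b+1)$ independent centred variables bounded by $C/b$. It is therefore bounded by $C$ and has variance at most $C/b$. The vector $\hat P_s^{1/2}$ is the normalization of $e^{-\lambda(\hat f_s-f_s)/2}P_s^{1/2}$, so
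$$\E\,|\hat P_s^{1/2}-P_s^{1/2}|^2\le4\sum_oP_s(o)\,\E\big(e^{-\lambda(\hat f_s(o)-f_s(o))/2}-1\big)^2\le C_D/b.$$
By the triangle inequality in $L^2(\vartheta^2ds)$, applied for each $o$, we get $\E|\hat\Psi-\Psi_x(\nu)|^2\le C_D/b$. Some outcome satisfies this bound.
\end{proof}

The next lemma turns the bound on $|Y_x|$ into a bound on a derivative. We write $\|\cdot\|_{HS}$ and $\|\cdot\|_{\mathrm{tr}}$ for the Hilbert--Schmidt and trace norms.

\begin{lemma}\label{Lemma:Entropy}
Let $Y$ be a nonempty set of at most $e^N$ points in a Euclidean space $H$, where $N>0$. Let $0<\delta<1$ and $\ell=\log\delta^{-2}$. There is a smooth map $Q$ from $H$ to the convex hull of $Y$ such that, whenever $\operatorname{dist}(y,Y)\le\delta$,
$$|Q(y)-y|^2\le3/\ell,\qquad\|\dd Q(y)\|_{HS}^2\le3N/\ell.$$
\end{lemma}
\begin{proof}
Let $M_t(y)$ be the mean of the points $a\in Y$ with weights $e^{-t|a-y|^2/2}$. Let $g$ be a standard Gaussian vector in $H$, and put $Q_t(y)=\E M_t(y+g/\sqrt t)$. Fix $y$ within $\delta$ of $Y$ and set
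\begin{align*}
r(t)&=\E|M_t(y+g/\sqrt t)-y|^2,\\
F(t)&=\E\log\sum_{a\in Y}\exp\big(\sqrt t\,(a-y)\cdot g-t|a-y|^2/2\big).
\end{align*}
Write $\langle\cdot\rangle$ for the average with the weights in the last sum, so that $\langle a\rangle=M_t(y+g/\sqrt t)$. Gaussian integration by parts gives
$$F'(t)=\tfrac12\E\big(\langle|a-y|^2\rangle-|\langle a-y\rangle|^2\big)-\tfrac12\E\langle|a-y|^2\rangle=-\tfrac12r(t).$$
We have $F(0)\le N$. Keeping only the point of $Y$ nearest to $y$ shows that $F(t)\ge-t\delta^2/2$. Therefore
$$\int_0^{N/\delta^2}r(t)\,dt\le3N.$$
Integration by parts also gives $\partial_iQ_t(y)=\sqrt t\,\E[g_i\langle a-y\rangle]$. So $\|\dd Q_t(y)\|^2_{HS}\le t\,r(t)$ by Bessel's inequality, and clearly $|Q_t(y)-y|^2\le r(t)$. Put
$$Q=\frac1\ell\int_N^{N/\delta^2}Q_t\,\frac{dt}t.$$
Both estimates follow from Jensen's inequality.
\end{proof}

From now on $\eta=(\log b)^{-1/4}$. Apply Lemma \ref{Lemma:Entropy} to $Y_x$, with $N=C_Db$ and $\delta=C_Db^{-1/2}$, and define
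$$\Theta_x=Q\circ\Psi_x:U_x\to\ell^2(B(x,b^2)).$$

\begin{lemma}\label{Lemma:Theta}
On $U_x$ we have $3/4\le|\Theta_x|\le1$. For $x\sim y$, $g\in G_y$, and every linear contraction $J$ from a Euclidean space to $T_x$, we have
$$|\Theta_y\circ(\sigma_x+g)-\Theta_x|\le C_D\eta^2,\quad|\dd\Theta_x(V_x)|\le C_D\eta^2,\quad\|\dd\Theta_x\circ J\|_{\mathrm{tr}}\le C_D\eta^2b^{-1/2}.$$
\end{lemma}
\begin{proof}
Lemma \ref{Lemma:Entropy} gives $|\Theta_x|\le1$, $|\Theta_x-\Psi_x|\le C\eta^2$ and $\|\dd Q\|_{HS}\le C_D\eta^2\sqrt b$. With Lemma \ref{Lemma:Psi}(2) and (3), this proves everything except the last estimate. By Lemma \ref{Lemma:Psi}(1), row $o$ of the matrix $\dd\Psi_x\circ J$ has Euclidean norm at most $C_D\Psi_x(o)/b$. Hence $\|\dd\Psi_x\circ J\|_{HS}\le C_D/b$. Finally $\|\dd\Theta_x\circ J\|_{\mathrm{tr}}\le\|\dd Q\|_{HS}\|\dd\Psi_x\circ J\|_{HS}$.
\end{proof}

\subsection{Differential forms}

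Let $\Sp$ be a finite dimensional complex Hilbert space. No constant below depends on $\Sp$. Call a tuple $(\xi_1,\dots,\xi_j)$ in $T_x$ \emph{admissible} if $\|\sum c_i\xi_i\|\le|c|$ for all $c\in\R^j$. For an alternating $j$-form $\omega$ on $T_x$ with values in $\Sp$, let $|\omega|$ be the supremum of $\|\omega(\xi_1,\dots,\xi_j)\|$ over admissible tuples. Clearly $|L^*\omega|\le\|L\|^j|\omega|$ for a linear map $L$.

\begin{lemma}\label{Lemma:Exterior}
Let $\omega$ be a $j$-form.
\begin{enumerate}
\item $|\iota_\xi\omega|\le\sqrt{ej}\,\|\xi\|\,|\omega|$.
\item Let $\Lambda$ be a linear map from $T_x$ to a Euclidean space, and let $\alpha:T_x\to\cL(\Sp)$ be linear with $\|\alpha(\xi)\|\le|\Lambda\xi|$. Then $|\alpha\wedge\omega|\le\sup_J\|\Lambda J\|_{\mathrm{tr}}\,|\omega|$, where $J$ runs over the contractions $\R^{j+1}\to T_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\|\xi\|=1$ and let $(\xi_2,\dots,\xi_j)$ be admissible. Put $c=\sqrt{1-1/j}$. By the Cauchy--Schwarz inequality $(\xi/\sqrt j,c\xi_2,\dots,c\xi_j)$ is admissible, and $c^{j-1}\ge e^{-1/2}$.

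(2) An admissible tuple $(\xi_0,\dots,\xi_j)$ is the image of an orthonormal basis under a contraction $J$. A change of orthonormal basis changes the value of $\alpha\wedge\omega$ only by a sign. So we may assume that the vectors $\Lambda\xi_i$ are orthogonal, and then $\sum|\Lambda\xi_i|=\|\Lambda J\|_{\mathrm{tr}}$. Now expand the wedge product, and note that subtuples of admissible tuples are admissible.
\end{proof}

For a bounded continuous $j$-form $\omega$ on $U_x$ define
$$N(\omega)=\sup_{U_x}\max\big(|\omega|,\ b^{-1/2}|\iota_{V_x}\omega|\big).$$

\begin{lemma}\label{Lemma:Pullback}
Let $\psi:U_x\to U_y$ have order $\tau$ and linear part $L$. Then $N(\psi^*\omega)\le CN(\omega)$. Suppose that $\zeta:U_x\to T_y$ is continuous and $\|\zeta-aV_y\circ\psi\|\le8$, where $a\in\{0,1\}$. Then the form $I\omega(\nu)=L^*\iota_{\zeta(\nu)}\omega(\psi\nu)$ satisfies $N(I\omega)\le C\sqrt{b/\tau}\,N(\omega)$.
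\end{lemma}
\begin{proof}
Let $\omega$ have degree $j$ and $N(\omega)=1$. At a given point write $V=V_y\circ\psi$, $LV_x=V+\xi$ and $\zeta=aV+\xi'$. Then $\|\xi\|\le4\tau$ and $\|\xi'\|\le8$. Put $\theta=e^{-\tau j/(2b)}$. On forms of degree at least $j-2$ the map $L^*$ has norm at most $C\theta$. We have $\sqrt j\,\theta\le C\sqrt{b/\tau}$ and $j\theta\le Cb/\tau$. So Lemma \ref{Lemma:Exterior}(1) gives $|\psi^*\omega|\le1$ and
\begin{align*}
|\iota_{V_x}\psi^*\omega|&=|L^*(\iota_V\omega+\iota_\xi\omega)|\le C(\sqrt b+\tau\sqrt j)\theta\le C\sqrt b,\\
|I\omega|&=|L^*(a\iota_V\omega+\iota_{\xi'}\omega)|\le C(\sqrt b+\sqrt j)\theta\le C\sqrt{b/\tau},\\
|\iota_{V_x}I\omega|&=|L^*(\iota_{a\xi-\xi'}\iota_V\omega+\iota_\xi\iota_{\xi'}\omega)|\le C(\sqrt{jb}+\tau j)\theta\le Cb/\sqrt\tau.\qedhere
\end{align*}
\end{proof}

Let $W_x$ be the space of bounded continuous $\Sp$-valued forms $\omega=\sum_j\omega_j$ on $U_x$ whose distributional exterior derivative is also bounded and continuous. It is a Banach space with the norm
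$$\|\omega\|=\|\omega\|_0+\eta\|\dd\omega\|_0,\qquad\text{where }\|\omega\|_0=\max_j(\sqrt b/\eta)^jN(\omega_j).$$
By mollification, the usual formulas for pullbacks, products with smooth functions and homotopies hold in $W_x$. Commutators with $\dd$ are graded.

The \emph{type} of $x$ is the isomorphism class of $B(x,b^2+2)$ as an ordered metric space with base point $x$. There are finitely many types. For points of the same type we identify $U_x$, $\Theta_x$ and $W_x$ by the unique isomorphism of the balls. The following proposition is the goal of this section.

\begin{proposition}\label{Prop:Complexes}
There is an absolute constant $C_0$ with the following property. Let $\varepsilon>0$, and let $b$ be large in terms of $D$ and $\varepsilon$. For $x\sim y\sim w\sim x$ there are chain maps $\phi_{xy}:W_y\to W_x$ which fix the constant functions, and maps $k_{xyw}:W_w\to W_x$ and $h_x:W_x\to W_x$ of degree $-1$, such that:
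\begin{enumerate}
\item $\phi_{xy}\phi_{yw}-\phi_{xx}\phi_{xw}=[\dd,k_{xyw}]$ and $\phi_{xx}^2-1=[\dd,h_x]$.
\item $\|\phi_{xy}\|\le C_0$, $\|k_{xyw}\|\le\varepsilon$, $\|h_x\|\le\varepsilon$ and $\|\dd\|\le1/\eta$.
\item $\phi_{xy}$ and $k_{xyw}$ are norm limits of finite rank operators.
\item Let $F:\ell^2(B(x,b^2+1))\to\cL(\Sp)$ be smooth with $\|F\|,\|\dd F\|\le1$. Let $F_x$ and $F_y$ be multiplication by $F\circ\Theta_x$ and $F\circ\Theta_y$. Then
$$\|F_x\|\le2,\qquad\|[\dd,F_x]\|\le\varepsilon,\qquad\|F_x\phi_{xy}-\phi_{xy}F_y\|\le\varepsilon.$$
\end{enumerate}
Only finitely many distinct operators $\phi_{xy},k_{xyw},h_x$ occur. They are obtained from those for $\Sp=\C$ by tensoring with the identity of $\Sp$.
\end{proposition}
\begin{proof}
Choose a smooth probability density on $T_y$, supported in $G_y$ and depending only on the type of $y$. Let $\phi_{xy}$ be the average of $(\sigma_x+g')^*$ over $g'\in G_y$. An affine homotopy $\psi_s$ with linear parts $L_s$ gives the operator
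$$K\omega(\nu)=\int_0^1L_s^*\iota_{\partial_s\psi_s(\nu)}\omega(\psi_s\nu)\,ds,\qquad[\dd,K]=\psi_1^*-\psi_0^*.$$
Let $h'_x$ and $k_{xyw}$ be the averages of these operators for the homotopies in Lemma \ref{Lemma:Maps}(2) and (3), with $g,g',g''$ independent. Put $h_x=h_x'(1+\phi_{xx})$. Then (1) holds. These operators are determined by the types and the relative positions of the points, so there are finitely many.

For a homogeneous operator $T$ we have
\begin{equation}\label{eq:graph}
\|T\|\le\|T\|_0+\eta\|[\dd,T]\|_0.
\end{equation}
Lemma \ref{Lemma:Pullback} gives $\|\phi_{xy}\|_0\le C$. Since $\int_0^1s^{-1/2}ds=2$, it also bounds $k_{xyw}$ and $h_x$ by $C\sqrt b$ in the norm $N$. They lower the degree by one, so $\|k_{xyw}\|_0,\|h_x\|_0\le C\eta$. Now (2) follows from (1) and \eqref{eq:graph}.

Averaging over the last translation makes $\phi_{xy}$ and $k_{xyw}$ integral operators between bounded domains, with kernels that extend smoothly to the ambient affine spaces. Approximating the kernels in $C^1$ by polynomials proves (3).

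For (4), we have $\|F_x\|_0\le1$, and $[\dd,F_x]$ is the wedge product with $\alpha=\dd(F\circ\Theta_x)$. We have $\iota_{V_x}(\alpha\wedge\omega)=\alpha(V_x)\omega-\alpha\wedge\iota_{V_x}\omega$. So Lemmas \ref{Lemma:Theta} and \ref{Lemma:Exterior}(2) give
$$N(\alpha\wedge\omega)\le C_D\eta^2b^{-1/2}N(\omega).$$
This operator raises the degree by one, so $\|[\dd,F_x]\|_0\le C_D\eta$. The first estimate displayed in Lemma \ref{Lemma:Theta} gives $\|F_x\phi_{xy}-\phi_{xy}F_y\|_0\le C_D\eta^2$. Since $[\dd,[\dd,F_x]]=0$ and $[\dd,\phi_{xy}]=0$, part (4) follows from \eqref{eq:graph}.
\end{proof}

\section{Spaces with bounded geometry}

We return to the metric space $(X,d)$ of Section 2. We first show that, after multiplication by a Bott element, every $K$-theory class can be cut into bounded and widely separated pieces. We then apply this to the obstruction algebra.

\subsection{Unconditional algebras}

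Let $I$ be a set with a map to $X$, let $\mathcal R$ be a unital Banach algebra, and let $q\in[1,\infty)$. Let $\mathcal M(\mathcal R)$ be the Banach algebra of $I\times I$ matrices over $\mathcal R$ with finite norm
$$\|T\|=\big\|(\|T_{ij}\|)_{i,j}\big\|_{\cL(\ell^q(I))}.$$
A subset $Y\subseteq X$ defines a diagonal idempotent $\chi_Y$. Propagation is measured with the blocks $T_{xy}=\chi_{\{x\}}T\chi_{\{y\}}$.

\begin{definition}
An \emph{unconditional algebra over $X$} is a closed subalgebra $\cB$ of some $\mathcal M(\mathcal R)$ which is stable under left and right multiplication by all $\chi_Y$, and in which the elements of finite propagation are dense.
\end{definition}

The algebra $B^1(P_d)$ is unconditional, with $I=Z_d\times\N$, $\mathcal R=\C$ and $q=1$. So is $A^{p,q}(P_d)$, with $I=X$ and $\mathcal R=\cL(\ell^p(Z_d\times\N))$. A bounded function of $t$ can be viewed as a block diagonal matrix over $I\times[0,\infty)$, so the corresponding obstruction algebras are unconditional too. In the same way the class is closed under $\cB\mapsto M_k(\cB)$ and $\cB\mapsto C_0(\R,\cB)$.

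For a Banach space $W$ let $\mathcal F(W)$ be the algebra of finite rank operators. Inside $\mathcal M(\mathcal R\hat\otimes\cL(W))$, formed with the projective tensor product, let $\mathfrak A$ be the closed algebra generated by $\cB$, $\cL(W)$ and the $\chi_Y$. Let $\fJ$ be the closure of the algebraic tensor product $\cB\otimes\mathcal F(W)$. It is an ideal in $\mathfrak A$. Since $\mathcal F(W)$ is a directed union of matrix algebras, $K_*(\fJ)=K_*(\cB)$.

Let $T,T'\in\cB+\C1$ have finite propagation, and let $a_{xy}$ and $a_{xyw}$ take finitely many values in $\cL(W)$. By the definition of the norm,
\begin{equation}\label{eq:Schur}
\begin{aligned}
\Big\|\sum T_{xy}\otimes a_{xy}\Big\|&\le\|T\|\sup\|a_{xy}\|,\\
\Big\|\sum T_{xy}T'_{yw}\otimes a_{xyw}\Big\|&\le\|T\|\|T'\|\sup\|a_{xyw}\|,
\end{aligned}
\end{equation}
where the sums are taken entrywise. These elements lie in $\mathfrak A$. They lie in $\fJ$ if a factor $T$ or $T'$ is in $\cB$ and the coefficients are in the closure of $\mathcal F(W)$. To see this, partition $X$ into finitely many widely separated sets. Between two of these sets, $T$ and $T'$ have at most one nonzero block in each row and column, so the coefficients act as functions of $x$ alone. In particular, entrywise multiplication by a scalar function on $X\times X$ with finitely many values preserves $\cB$.

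\begin{definition}
Let $L\ge2R$. A set $Y\subseteq X$ is \emph{$(R,L)$-sparse} if any two of its points are at distance at most $R$ or more than $L$. Then $d(x,y)\le R$ is an equivalence relation on $Y$, and we call its classes \emph{clusters}. Let $\cB[Y]$ be the algebra of those $T\in\cB$ with $T_{xy}=0$ unless $x$ and $y$ lie in a common cluster.

An \emph{$(R,L)$-sparse field} is a family $(Y_z)_{z\in\R^n}$ of $(R,L)$-sparse sets such that the sets $\{z:x\in Y_z\}$, for $x\in X$, are open and only finitely many of them are distinct.
\end{definition}

\subsection{Cutting a $K$-theory class}

\begin{proposition}\label{Prop:Cut}
Let $\cB$ be an unconditional algebra over $X$ and let $a\in K_*(\cB)$. There is $R>0$ such that, for every $L\ge2R$, there are an even integer $n$ and an $(R,L)$-sparse field $(Y_z)_{z\in\R^n}$ with the following property. The image of $a$ under the Bott isomorphism $K_*(\cB)\cong K_*(C_0(\R^n,\cB))$ comes from the $K$-theory of
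$$\cN=\{f\in C_0(\R^n,\cB):f(z)\in\cB[Y_z]\text{ for all }z\}.$$
\end{proposition}
\begin{proof}
After suspending and passing to matrices, we may assume that $a=[u]\in K_1(\cB)$, where $u,v\in1+\cB$ have finite propagation and
$$\|uv-1\|,\ \|vu-1\|\le\delta_0.$$
Here $\delta_0$ is a small absolute constant, fixed in Step 2. Put $M=\max(1,\|u\|,\|v\|)$. Choose $r>0$ such that $u$ and $v$ have propagation at most $r/2$. Join two points of $X$ by an edge if their distance is at most $r$. This graph has bounded degree, and its metric satisfies $d\le r\rho$. We apply Proposition \ref{Prop:Complexes} to it, with a small $\varepsilon$ depending only on $M$. This fixes $b$ and $\eta$.

Let $c:X\to\{1,\dots,n\}$, with $n$ even, be a colouring which is injective on $\rho$-balls of radius $b^2+1$. It will be chosen in Step 4, and no norm bound before that point depends on it. Let $c_*$ be the linear map sending $\delta_x$ to the $c(x)$-th basis vector of $\R^n$. Let $\Sp$ be the spinor space of $\R^{n+1}$, with self-adjoint Clifford multiplication $\mathrm{cl}$. Fix a smooth function $\vartheta_0$ which equals $0$ near $0$ and $\pi$ on $[1/4,\infty)$, and put
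$$\beta(z)=\tfrac12+\tfrac12\,\mathrm{cl}\big(\sin\vartheta_0(|z|)\,z/|z|,\ \cos\vartheta_0(|z|)\big),\qquad z\in\R^n.$$
This is a smooth projection, equal to a constant $\beta_\infty$ for $|z|\ge1/4$. We have $\|\dd\beta\|\le C$ independently of $n$, and $[\beta]-[\beta_\infty]$ is a Bott generator.

\smallskip\noindent\emph{Step 1: the transfer.}
Let $W$ be the direct sum of one copy of $W_x\oplus W_x$ for each type, with the maximum norm. We work in the corner of $\mathfrak A$ whose fibre over $x$ is the summand belonging to the type of $x$, and we write $1$ for its unit. Invertible elements of the corner are extended by the identity. Put
$$\Phi(T)=\sum T_{xy}\otimes\phi_{xy},\qquad H(u,v)=\sum u_{xy}v_{yw}\otimes k_{xyw}+\sum\chi_{\{x\}}\otimes h_x.$$
Only triples with $x\sim y\sim w\sim x$ contribute. By Proposition \ref{Prop:Complexes}(1),
$$\Phi(u)\Phi(v)=1+\Phi(1)\Phi(uv-1)+[\dd,H(u,v)].$$
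Write $H=H(u,v)$ and $H'=H(v,u)$, and define
$$D_u=\begin{pmatrix}\dd-H&\Phi(u)\\ \Phi(v)&-\dd+H'\end{pmatrix}.$$
Since $\Phi(u)$ and $\Phi(v)$ commute with $\dd$,
\begin{equation}\label{eq:square}
D_u^2-1=\begin{pmatrix}\Phi(1)\Phi(uv-1)+H^2&\Phi(u)H'-H\Phi(u)\\ H'\Phi(v)-\Phi(v)H&\Phi(1)\Phi(vu-1)+H'^2\end{pmatrix}.
\end{equation}
By \eqref{eq:Schur} this has norm at most $C\delta_0+C\varepsilon M^4$. This is where unconditionality is essential: the constant multiplying $\delta_0$ does not depend on the propagation of $uv-1$.

Let $D_1$ be the same operator for $u=v=1$. Then $D_u-D_1\in\fJ$ by Proposition \ref{Prop:Complexes}(3). Grade $W_x\oplus W_x$ by the parity of forms on the first summand, and by the opposite parity on the second. Both $D_u$ and $D_1$ are odd. Let $\Pi$ be the projection onto the odd part.

\smallskip\noindent\emph{Step 2: twisting.}
For $z\in\R^n$ and $t\in[0,1]$, let $e_{z,t}\in\mathfrak A$ be the idempotent which acts over $x$ as multiplication by $\beta(z-t\,c_*\Theta_x)$. Only finitely many maps $c_*\Theta_x$ occur, so $e_{z,t}$ is norm continuous in $(z,t)$. For $|z|\ge5/4$ it equals $e_\infty$, the multiplication by $\beta_\infty$.

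Let $e=e_{z,t}$, and let $D_\bullet$ be $D_u$ or $D_1$. Proposition \ref{Prop:Complexes}(2), (4) and \eqref{eq:Schur} give $\|e\|\le C$ and $\|[D_\bullet,e]\|\le C\varepsilon M^2$. Hence
$$(eD_\bullet e)^2=eD_\bullet^2e+e[D_\bullet,e]^2e=e+E,\qquad\|E\|\le C\delta_0+C\varepsilon M^4.$$
We fix $\delta_0$, and then $\varepsilon$, so that this bound and the bound for \eqref{eq:square} are at most $1/2$. Then $eD_\bullet e$ is invertible in $e\mathfrak Ae$, with
\begin{equation}\label{eq:Neumann}
(eD_\bullet e)^{-1}=eD_\bullet e\sum_{i\ge0}(-E)^i.
\end{equation}
Define
\begin{equation}\label{eq:tau}
\tau(e)=1+\Pi(eD_1e)^{-1}e(D_u-D_1)e\in1+\fJ.
\end{equation}
This equals $(eD_1e)^{-1}(eD_ue)$ on the odd part of the range of $e$, and the identity on the complement. So it is invertible, and its inverse is obtained by exchanging $D_1$ and $D_u$. Thus
$$\Omega_t(z)=\tau(e_{z,t})\tau(e_\infty)^{-1}$$
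is a path of invertible elements of $1+C_0(\R^n,\fJ)$.

\smallskip\noindent\emph{Step 3: the class of $\Omega_t$.}
Let $\tau$ be the element \eqref{eq:tau} for $\Sp=\C$ and $e=1$. Then $\tau(e_{z,0})=\tau\otimes\beta(z)+1\otimes(1-\beta(z))$. So $[\Omega_1]=[\Omega_0]$ is the Bott image of $[\tau]$. We claim that $[\tau]=[u]$.

Write $W_x=\C\oplus\bar W_x$, where $\bar W_x$ consists of the forms whose part of degree zero vanishes at $\bar x$. The operators $D_u$ and $D_1$ preserve the constants, so they and their inverses are upper triangular. On the constants $D_1^{-1}D_u=\operatorname{diag}(v,u)$, and the odd part of this is $u$. Hence $[\tau]=[u]+[\bar\tau]$, where $\bar\tau$ is the compression of $\tau$ to the spaces $\bar W_x$.

We now work with compressed operators. Since $U_x$ is star-shaped, the Poincar\'e lemma gives a bounded operator $\kappa_x$ of degree $-1$ on $\bar W_x$ with $[\dd,\kappa_x]=1$. Let $\kappa$ act over $x$ as $\operatorname{diag}(\kappa_x,-\kappa_x)$. For $s\in[0,1]$ and $\lambda\ge0$ put
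$$D(s,\lambda)=(1-s)D_1+sD_u+\lambda\kappa.$$
Decompose $D(s,\lambda)^2$ by its effect on the degree of forms. No component raises the degree. The components which lower it have nilpotent sum, because the spaces $U_x$ have bounded dimension. The component which preserves the degree is $\lambda+G_s$, where $G_s$ is independent of $\lambda$ and bounded in $s$. So $D(s,\lambda)$ is invertible whenever $\lambda+G_s$ is.

By \eqref{eq:square} and the choice of $\delta_0$, this holds for $s\in\{0,1\}$ and all $\lambda\ge0$. It holds for all $s$ when $\lambda$ is large. Consider the odd part of $D(0,\lambda)^{-1}D(s,\lambda)$, extended by the identity. It lies in $1+\fJ$. Starting at $(s,\lambda)=(1,0)$, first increase $\lambda$ and then decrease $s$ to $0$. This connects $\bar\tau$ to $1$ and proves the claim.

\smallskip\noindent\emph{Step 4: the support of $\Omega_1$.}
We have
$$\Omega_1(z)-1=\big(\tau(e_{z,1})-\tau(e_\infty)\big)\tau(e_\infty)^{-1}.$$
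Express the three terms on the right by \eqref{eq:tau} and its inverse, and truncate each series \eqref{eq:Neumann} at a common index. Call the result $\Omega'(z)-1$. It belongs to $C_0(\R^n,\fJ)$. Our bounds for $\|D_\bullet\|$, $\|e\|$ and $\|E\|$ do not depend on the colouring. So the index can be chosen independently of the colouring in such a way that
\begin{equation}\label{eq:close}
\|\Omega'-\Omega_1\|<\|\Omega_1^{-1}\|^{-1}.
\end{equation}
Now $\Omega'(z)-1$ is a sum of words of bounded length in operators of $\rho$-propagation at most one, and each word contains a factor $e_{z,1}-e_\infty$. Hence there is an integer $l\ge1$, independent of the colouring, with the following property. The block $(\Omega'(z)-1)_{xy}$ vanishes unless $\rho(x,y)\le l$ and both $x$ and $y$ are within $\rho$-distance $l$ of
$$X_z=\{x:|z-c_*\Theta_x(\nu)|<1/4\text{ for some }\nu\in U_x\}.$$

Put $R=2r(b^2+l)$ and let $L\ge2R$. By bounded geometry we can choose the colouring so that distinct points of the same colour are at $d$-distance more than $L+R$.

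Let $Q_x$ be the set of colours in the $\rho$-ball $B(x,b^2)$. Let $z_{Q}$ denote the restriction of $z$ to a set $Q$ of coordinates. Define
$$\theta_y(z)=\max_{\rho(x,y)\le l}\min\big(1,\,4(|z_{Q_x}|-|z_{Q_x^c}|)_+\big),\qquad Y_z=\{y:\theta_y(z)>0\}.$$
The functions $\theta_y$ are continuous, and only finitely many are distinct. Two sets of coordinates which each carry more than half of $|z|^2$ must meet. So if $y,y'\in Y_z$, there are points $o,o'$ of the same colour with $d(y,o),d(y',o')\le R/2$. If $o=o'$ then $d(y,y')\le R$, and otherwise $d(y,y')>L$. Thus $(Y_z)$ is an $(R,L)$-sparse field.

The vector $c_*\Theta_x(\nu)$ is supported in $Q_x$ and has norm at least $3/4$. So $x\in X_z$ implies $|z_{Q_x}|\ge1/2$ and $|z_{Q_x^c}|\le1/4$. Hence $\theta_y(z)=1$ when $y$ is within $\rho$-distance $l$ of $X_z$. Consider entrywise multiplication by
$$m_z(x,y)=\theta_x(z)\,\theta_y(z)\,1_{\{d(x,y)\le R\}}.$$
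It is contractive, it fixes $\Omega'-1$, and it maps $C_0(\R^n,\cB)\otimes\mathcal F(W)$ into $\cN\otimes\mathcal F(W)$. Approximate $\Omega'-1$ by an element of $C_0(\R^n,\cB)\otimes\mathcal F(W)$ and apply this multiplier. We obtain $\Omega''\in1+M_k(\cN)$, for some $k$, which still satisfies \eqref{eq:close}.

So $\Omega''$ is invertible and has the same class as $\Omega_1$. Moreover $\Omega''(z)$ commutes with $\chi_Y$ for every cluster $Y$ of $Y_z$, and is the identity outside $Y_z$. The same is then true of its inverse, which therefore lies in $1+M_k(\cN)$. Thus $\Omega''$ defines the required class in $K_1(\cN)$.
\end{proof}

\subsection{Main result and proof}

\begin{theorem}\label{Thm:Main}
Let $X$ have bounded geometry and let $p,q\in[1,\infty)$. Then the assembly maps
$$KX^1_*(X)\to K_*(B^1(X))\qquad\text{and}\qquad KX^p_*(X)\to K_*(A^{p,q}(X))$$
are isomorphisms.
\end{theorem}
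\begin{proof}
Let $B$ be $B^1$ or $A^{p,q}$. By Lemma \ref{Lemma:Domain} it suffices to prove \eqref{eq:obstruction}. Let $\cB=B_{L,0}(P_d)$ and $a\in K_*(\cB)$. Take $R$ from Proposition \ref{Prop:Cut} and put $d'=R+2d$. We show that $a$ maps to zero in the $K$-theory of $\cB'=B_{L,0}(P_{d'})$.

Let $(Y_z)$ be the $(R,2d'+2d)$-sparse field given by the proposition. The closed $d$-neighbourhoods $Y_z'$ of the sets $Y_z$ form a $(d',2d')$-sparse field. The clusters of a $(d',2d')$-sparse set $Y$ span a family $\mathcal C(Y)$ of disjoint simplices in $P_{d'}$. Put $\mathcal E(Y)=B_{L,0}(\mathcal C(Y))\subseteq\cB'$. This algebra increases with $Y$, and its $K$-theory vanishes by Lemma \ref{Lemma:Swindle}.

A point of $\pi^{-1}(x)\subseteq Z_d$ is supported within distance $d$ of $x$. So the inclusion $\cB\to\cB'$ maps $\cB[Y_z]$ into $\mathcal E(Y'_z)$. Here we use that cutting down to the clusters is contractive, so that $\cB[Y_z]$ is the closure of its intersection with the uncompleted algebra. Therefore $\cN$ is mapped into
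$$\cN'=\{f\in C_0(\R^n,\cB'):f(z)\in\mathcal E(Y_z')\text{ for all }z\}.$$

We claim that $K_*(\cN')=0$. Only finitely many sets $Y^1,\dots,Y^k$ occur among the $Y_z'$. Number them so that $Y^i\supsetneq Y^j$ implies $i<j$, and put $\Sigma_j=\{z:Y'_z=Y^j\}$. The set $O_j=\{z:Y_z'\supseteq Y^j\}$ is open, and $\Sigma_1\cup\dots\cup\Sigma_j=O_1\cup\dots\cup O_j$. The functions in $\cN'$ which vanish outside this union form an ideal $\cN'_j$. Restriction to $\Sigma_j$ gives
$$\cN'_j/\cN'_{j-1}\cong C_0(\Sigma_j,\mathcal E(Y^j)).$$
It is onto because $\Sigma_j$ is closed in $O_j$ and $C_0(O_j,\mathcal E(Y^j))\subseteq\cN'_j$.

Let $\mathcal E$ be a Banach algebra with $K_*(\mathcal E)=0$. Then $K_*(C_0(\Sigma,\mathcal E))=0$ when $\Sigma$ is an open box in $\R^n$, by Bott periodicity. The same follows for finite unions of boxes by Mayer--Vietoris, for open sets by continuity, and for differences of open sets by the six term sequence. So all the quotients above have zero $K$-theory, which proves the claim.

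The Bott image of $a$ comes from $K_*(\cN)$, so it maps to zero in $K_*(C_0(\R^n,\cB'))$. By Bott periodicity, $a$ maps to zero in $K_*(\cB')$.
\end{proof}

\section{Applications}

\subsection{$K$-theory of $L^p$ Roe algebras}

The $L^p$ assembly map is the composite of the assembly map for $A^{p,p}$ with the map induced by the inclusion $\iota:A^{p,p}(X)\to B^p(X)$. Theorem \ref{Thm:Main} therefore gives the following.

\begin{corollary}\label{Cor:Compare}
Let $X$ have bounded geometry and let $p\in[1,\infty)$.
\begin{enumerate}
\item The groups $K_*(A^{p,q}(X))$ do not depend on $q\in[1,\infty)$. For $p=2$ they are the coarse $K$-homology groups of $X$.
\item The $L^p$ assembly map has the same image as $\iota_*$, and its kernel is isomorphic to that of $\iota_*$. In particular, the $L^p$ coarse Baum-Connes conjecture holds for $X$ if and only if $\iota_*$ is an isomorphism.
\end{enumerate}
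\end{corollary}

For example, suppose that $N_r\le Ce^{hr}$. Let $P\in B^p(X)$ be an idempotent with $\|P_{xy}\|\le C'e^{-h'd(x,y)}$ for some $h'>h$. By the Schur test $P\in A^{p,p}(X)$, so $[P]$ lies in the image of the assembly map.

\subsection{Positive scalar curvature}

\begin{theorem}\label{Thm:PSC}
Let $M$ be a complete connected spin manifold with Ricci curvature bounded below and scalar curvature at least $\kappa>0$. Then the class $[D]\in K_*(M)$ of the Dirac operator maps to zero in the coarse $K$-homology of $M$.
\end{theorem}
\begin{proof}
Constants in this proof depend on $M$. Let $X$ be a maximal $1$-separated subset of $M$. Choose a Borel partition $(M_x)_{x\in X}$ into sets of positive volume, with $M_x$ in the closed unit ball about $x$. The Bishop--Gromov inequality gives $N_r\le Ce^{Cr}$, so $X$ has bounded geometry.

The partition cuts an operator $T$ on $L^2$ spinors into blocks $T_{xy}$. Let $\|T\|_u$ be the norm of $(\|T_{xy}\|)$ on $\ell^2(X)$. Let $\mathcal A$ be the closure in this norm of the bounded operators of finite propagation, and let $\mathcal J$ be the closure of the locally compact ones. It is an ideal in $\mathcal A$. Finite propagation speed and \eqref{eq:equiv} give $\|e^{isD}\|_u\le Ce^{C|s|}$. By truncating the Fourier integral, $f(D)\in\mathcal J$ whenever $\hat f$ is bounded and has Gaussian decay.

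Let $\chi$ be an odd normalizing function such that the Fourier transform of $\chi'$ is smooth and compactly supported. In the localization algebra, $[D]$ is the index of the path $t\mapsto\chi(D/(1+t))$ \cite{Yu97,WY}. This path has bounded propagation, and so do covering isometries for a map $M\to P_d$ given by a Lipschitz partition of unity. So the index and its pushforward can be formed in the unconditional norm. It follows that the assembly map for $A^{2,2}$ sends the coarse class of $[D]$ to the image of
$$\operatorname{ind}\chi(D)\in K_*(\mathcal J),$$
the index for the extension $0\to\mathcal J\to\mathcal A\to\mathcal A/\mathcal J\to0$. By Theorem \ref{Thm:Main}, it suffices to show that this index is zero.

Let $k_t$ be the kernel of the scalar heat semigroup $e^{-t\Delta}$. By the Lichnerowicz formula and semigroup domination \cite{HSU}, the kernel of $e^{-tD^2}$ is bounded pointwise by $e^{-\kappa t/4}k_t$. The Li--Yau Harnack inequality \cite{LY}, applied in each variable, gives $k_t(x',y')\le Ck_{t+1}(x'',y'')$ for $t\ge1/2$, $x',x''\in M_x$ and $y',y''\in M_y$. Let $e_x$ be the characteristic function of $M_x$, normalized in $L^2$. Then
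$$\|(e^{-tD^2})_{xy}\|\le Ce^{-\kappa t/4}\langle e_x,e^{-(t+1)\Delta}e_y\rangle.$$
The matrix of inner products is a compression of a contraction. Hence $\|e^{-tD^2}\|_u\le Ce^{-\kappa t/4}$ for $t\ge1/2$. It follows that the integral
$$\operatorname{sign}(D)-\operatorname{erf}(D)=\frac2{\sqrt\pi}\int_1^\infty De^{-D^2/2}\,e^{-(s^2-1/2)D^2}\,ds$$
converges in $\mathcal J$. The Fourier transform of $\chi-\operatorname{erf}$ is bounded with Gaussian decay, so also $\chi(D)-\operatorname{erf}(D)\in\mathcal J$. Thus $\chi(D)$ is congruent modulo $\mathcal J$ to the involution $\operatorname{sign}(D)\in\mathcal A$, which is odd when $\dim M$ is even. So its index vanishes.
\end{proof}

\begin{corollary}
A complete uniformly contractible manifold with Ricci curvature bounded below cannot have uniformly positive scalar curvature.
\end{corollary}
\begin{proof}
Such a manifold $M$ is contractible, hence spin, and $[D]\ne0$ because it restricts to a generator on a small open ball. Let $X$ be as above. Each $P_d$ is finite dimensional, so uniform contractibility gives a continuous coarse map $P_d\to M$ extending the inclusion of $X$. For large $d$ the composite $M\to P_d\to M$ is at bounded distance from the identity, hence properly homotopic to it. So $K_*(M)$ injects into coarse $K$-homology, and Theorem \ref{Thm:PSC} applies.
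\end{proof}

\section{Open problems}

\begin{question}
Does the $L^1$ coarse Baum-Connes conjecture hold for all proper metric spaces?
\end{question}
Our proof needs bounded geometry, most seriously to count paths in Lemma \ref{Lemma:Psi}(4). The theorem of \cite{ZZ} on finite asymptotic dimension does not need it.

\begin{question}
Let $1<p<\infty$. Which spaces with bounded geometry have the property that $A^{p,p}(X)\to B^p(X)$ induces an isomorphism on $K$-theory?
\end{question}
By Corollary \ref{Cor:Compare}, this comparison of two norms on one algebra is all that remains of the $L^p$ coarse Baum-Connes conjecture for these spaces.

\end{document}
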